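\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\q}{\mathrm q}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
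\numberwithin{equation}{section}

\title[Surface measure in arbitrary codimension]{Surface measure in arbitrary codimension on sub-Riemannian manifolds, with optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the area formula for the spherical and Hausdorff measures of submanifolds of any codimension in equiregular sub-Riemannian manifolds, with no negligibility assumption. For dimension $n$ and step $s$ it holds under H\"older regularity of order $ns/(n+s-1)$, and this order is optimal. For hypersurfaces, $C^1$ regularity suffices. The main tools are a blow-up theorem for $C^1$ submanifolds and a weighted version of Morse's decomposition lemma.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Computing the measure of a submanifold is one of the first tasks of geometric measure theory in a sub-Riemannian (SR) manifold. Gromov \cite[0.6.B]{Gro} gave a formula for the Hausdorff dimension of a smooth submanifold $\Sigma$. It assigns to each point an integer $d_\Sigma(p)$, now called the \emph{pointwise degree}, and the dimension is its maximum $N$, the \emph{degree} of $\Sigma$. In stratified groups, Magnani and Vittone \cite{MV} introduced an explicit measure $\mu_\Sigma$, which is the natural candidate to represent the spherical measure $\cS^N$ on $\Sigma$. Two facts are needed to turn it into an area formula: a blow-up at the points of degree $N$, and the $\cS^N$-negligibility of all the other points.

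In stratified groups the blow-up is known for $C^{1,1}$ submanifolds \cite{MV}. For $C^1$ submanifolds it is known in several classes \cite{Mag19} and in the Engel group \cite{CEM}. Negligibility has been proved for $C^1$ hypersurfaces \cite{Bal,Mag06}, curves \cite{KM} and transversal submanifolds \cite{MTV}, for $C^{1,1}$ submanifolds in step two \cite{Mag10}, and in the Engel group \cite{LM}. Its validity in arbitrary step is posed as an open question in \cite{Mag10}, together with the question whether $C^{1,1}$ regularity always suffices. The most recent result we know is due to Corni, Essebei and Magnani \cite{CEM}. It gives the area formula for $C^{1,\alpha}$ surfaces of degree $N\le4$ in the Engel group when $\alpha>(N-2)/N$.

Less is known outside groups. Ghezzi and Jean \cite{GJ} studied smooth strongly equiregular submanifolds, which have no points of lower degree. Karmanova and Vodopyanov \cite{KV} proved negligibility for almost every level set of a smooth contact map. Don and Magnani \cite[Theorem~1.6]{DM} obtained the area formula for $C^1$ hypersurfaces of equiregular SR manifolds, on Borel sets whose characteristic points are assumed to be negligible.

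Our aim is to remove from their theorem both the negligibility assumption and the restriction on the codimension, and to find the regularity that this requires. For a real number $k=l+\alpha$, with $l\ge0$ an integer and $0<\alpha\le1$, we write
\[
\cC^k=C^{l,\alpha}_{\rm loc}.
\]
For instance, $\cC^2=C^{1,1}_{\rm loc}$. All submanifolds are embedded, without boundary, and at least of class $C^1$. We set $\Sigma_D=\{p\in\Sigma:d_\Sigma(p)=D\}$. We call $\Sigma$ \emph{transversal} if its degree is the largest one that its dimension allows. The measure $\mu_\Sigma$ and the factors $\beta_\cS,\beta_\cH$ are defined in Section~\ref{sec:degree}.

\begin{theorem}[Area formula]\label{th:area}
Let $M$ be an equiregular SR manifold of step $s$, and let $\Sigma\subset M$ be a submanifold of dimension $n\ge1$ and degree $N$. Set
\begin{equation}\label{eq:kstar}
e=\min\{s-1,N-n\},\qquad k_*=\frac{n(1+e)}{n+e}\le\frac{ns}{n+s-1}.
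\end{equation}
Assume that either {\rm(a)} $\Sigma$ is of class $\cC^{k_*}$, or {\rm(b)} $\Sigma$ is transversal. Then $\cS^N(\Sigma\sm\Sigma_N)=0$, and for every Borel set $B\subset\Sigma$ we have
\begin{equation}\label{eq:area}
\mu_\Sigma(B)=\int_B\beta_\cS\,d\cS^N=\int_B\beta_\cH\,d\cH^N .
\end{equation}
Moreover, $\cS^N$ is finite on compact subsets of $\Sigma$, and $\Sigma$ has Hausdorff dimension $N$.
\end{theorem}

Since $k_*\le\min\{n,s\}$, the theorem covers all smooth submanifolds, and all $C^{1,1}$ surfaces in any step. For curves and horizontal submanifolds we have $k_*=1$, so (a) is no restriction. For Engel surfaces of degree $N\le4$ it gives the range of \cite{CEM} together with its endpoint. In codimension one we obtain the formula of Don and Magnani unconditionally.

\begin{corollary}[Hypersurfaces]\label{cor:hyper}
Let $M$ be an equiregular SR manifold of Hausdorff dimension $Q$, with a volume form $\omega$, and let $\Sigma\subset M$ be a $C^1$ hypersurface. Its characteristic set is $\cS^{Q-1}$-negligible. In the notation of \cite{DM}, every Borel set $B\subset\Sigma$ satisfies
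\[
\sigma^{SR}_\Sigma(B)=\int_B\|\omega\|_g\,\beta_{d,g}(\nu_\cD)\,d\cS^{Q-1}.
\]
\end{corollary}

The first ingredient is the blow-up, for which $C^1$ regularity is always enough. We denote by $A_p\Sigma$ the homogeneous tangent space, and by $\mathfrak s^N$, $\mathfrak h^N$ the Federer densities associated with $\cS^N$, $\cH^N$.

\begin{theorem}[Blow-up]\label{th:blowup}
Let $\Sigma$ be a $C^1$ submanifold of degree $N$ in an equiregular SR manifold, and let $p\in\Sigma_N$. Then $A_p\Sigma$ is a subgroup of the tangent group at $p$, and
\[
\mathfrak s^N(\mu_\Sigma,p)=\beta_\cS(p),\qquad \mathfrak h^N(\mu_\Sigma,p)=\beta_\cH(p).
\]
In particular, \eqref{eq:area} holds for all Borel sets $B\subset\Sigma_N$.
\end{theorem}

The second ingredient is an estimate of Sard type for the remaining points.

\begin{theorem}[Size of the sets of lower degree]\label{th:size}
Let $\Sigma$ be an $n$-dimensional submanifold of degree $N$ and class $\cC^k$, $k\ge1$, in an equiregular SR manifold of step $s\ge2$. Let $n\le D<N$ and $b=\min\{s-1,N-D\}$.
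\begin{itemize}
\item[(i)] If $k\ge1+b$, then $\Sigma_D$ is $\sigma$-finite with respect to $\cS^D$.
\item[(ii)] If $k<1+b$, then $\cS^\Theta(\Sigma_D)=0$, where $\Theta=D+n\big(\frac{1+b}{k}-1\big)$.
\end{itemize}
\end{theorem}

Thus, for $C^{s-1,1}$ submanifolds, $\Sigma\sm\Sigma_N$ has Hausdorff dimension at most $N-1$. In step two groups this is a result of \cite{Mag10}. Our last theorem shows that below the exponent $k_*$ even the dimension formula may fail.

\begin{theorem}[Optimality]\label{th:sharp}
Let $n,s\ge2$ and $1\le e\le s-1$ be integers, and let $1\le k<n(1+e)/(n+e)$. There exist a stratified group of step $s$ and an $n$-dimensional $\cC^k$ submanifold $\Sigma$ of degree $N=n+e$ such that $\Sigma\sm\Sigma_N$ has Hausdorff dimension larger than $N$.
\end{theorem}

Taking $e=s-1$, we see that $ns/(n+s-1)$ is the least exponent that works for all $n$-dimensional submanifolds in step $s$. In particular, $C^{1,1}$ regularity suffices for all of them if and only if $(n-2)(s-2)\le2$. This answers both questions of \cite{Mag10}. We do not claim that $k_*$ is optimal in each single ambient space.

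Several ideas come from earlier work. The computation of the densities follows the scheme of \cite{MV,Mag19,DM}. The double induction in Theorem~\ref{th:morse} is that of Morse's lemma \cite{Mor}, as presented in \cite{Ste}. H\"older and Lipschitz versions of the Morse--Sard theorem are in \cite{Nor,Bat}. What we add is a version of the lemma that respects a weighted frame, and a volume bound for the sets reached by merely continuous frames (Lemma~\ref{lem:reach}). Case (b) extends the negligibility theorem of \cite{MTV} from groups to manifolds. The examples are modelled on Kaufman's rank one map \cite{Kau}.

\section{Basic notions and tools}

Throughout, $(M,\cD,g)$ is a smooth connected equiregular SR manifold of dimension $\q$ and step $s$, with flag $0=\cD^0\subset\cD=\cD^1\subset\dots\subset\cD^s=TM$. Its distance is $d$ and its closed balls are $\B(p,r)$. We also denote by $g$ a fixed Riemannian extension of the SR metric. The Riemannian volume of a submanifold $P$ is $\sigma_P$.

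\subsection{Adapted frames and nilpotent approximation}

Let $V^j$ be the orthogonal complement of $\cD^{j-1}$ in $\cD^j$, and let $\pi_j$ be the orthogonal projection onto $V^j$. An \emph{adapted frame} is a smooth local orthonormal frame $(X_1,\dots,X_\q)$ where $X_i$ is a section of $V^{w_i}$ and $w_1\le\dots\le w_\q$. The Hausdorff dimension of $M$ is $Q=\sum_i w_i$.

Lie brackets make $T_pM=\bigoplus_jV^j_p\simeq\bigoplus_j\cD_p^j/\cD_p^{j-1}$ a stratified Lie algebra. With the Baker--Campbell--Hausdorff product it is the \emph{tangent group} $\G_p$. It has a left invariant SR distance $\widehat d_p$, with closed balls $\widehat\B_p(z,r)$. An adapted frame identifies $\G_p$ with $\R^\q$, where the dilations are $\delta_rx=(r^{w_i}x_i)_i$. The left invariant fields $\widehat X_i$ with $\widehat X_i(0)=e_i$ satisfy
\begin{equation}\label{eq:hatX}
\widehat X_i=\partial_i+\sum_{w_l>w_i}b_{il}\,\partial_l,\qquad \sum_iy_i\widehat X_i(ty)=y\quad(y\in\R^\q,\ t\in\R),
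\end{equation}
where the $b_{il}$ are polynomials. We set
\[
F_p(x)=\exp\Big(\sum_i x_iX_i\Big)(p),\qquad F_{p,r}=F_p\circ\delta_r.
\]
We use the following classical facts. For (i) see \cite[Theorem~4]{NSW}. For (ii) and (iii) see \cite{Bel,Jea} and \cite[Section~2.2]{DM}.

\begin{theorem}\label{th:known}
Fix an adapted frame near $p\in M$.
\begin{itemize}
\item[(i)] There are a neighborhood $W$ of $p$ and constants $C,r_0>0$ with the following property. If $r\le r_0$ and a Lipschitz curve $\gamma\colon[0,1]\to W$ satisfies $\dot\gamma=\sum_i h_iX_i(\gamma)$ with $|h_i|\le r^{w_i}$ a.e., then $d(\gamma(0),\gamma(1))\le Cr$.
\item[(ii)] The fields $X_i^r=r^{w_i}(F_{p,r}^{-1})_*X_i$ converge to $\widehat X_i$ locally uniformly on $\R^\q$ as $r\to0$.
\item[(iii)] We have $r^{-1}d(F_{p,r}(x),F_{p,r}(y))\to\widehat d_p(x,y)$ locally uniformly on $\R^\q\times\R^\q$. There is a bounded set $K$ such that $\B(p,r)\subset F_{p,r}(K)$ for all small $r$.
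\end{itemize}
\end{theorem}

\subsection{Degree and intrinsic measure}\label{sec:degree}

Let $\Sigma$ be an $n$-dimensional submanifold. Its \emph{homogeneous tangent space} and its \emph{pointwise degree} at $p$ are
\[
A_p\Sigma=\bigoplus_{j}\pi_j(T_p\Sigma\cap\cD^j_p),\qquad d_\Sigma(p)=\sum_jj\,\dim\pi_j(T_p\Sigma\cap\cD_p^j).
\]
We give the $n$-vector $X_{i_1}\wedge\dots\wedge X_{i_n}$ the degree $w_{i_1}+\dots+w_{i_n}$, and we denote by $\xi_D$ the component of degree $D$ of an $n$-vector $\xi$. Let $\tau(p)$ be a unit $n$-vector spanning $T_p\Sigma$. Using a basis of $T_p\Sigma$ adapted to the flag $(T_p\Sigma\cap\cD_p^j)_j$, one sees that $d_\Sigma(p)$ is the largest $D$ with $\tau_D(p)\ne0$. Hence $d_\Sigma$ is lower semicontinuous, the sets $\Sigma_D$ are Borel, and $\Sigma_N$ is open in $\Sigma$ for $N=\max d_\Sigma$. The submanifold is \emph{transversal} if $N=w_{\q-n+1}+\dots+w_\q$.

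\begin{definition}[Intrinsic measure and metric factors]
We set $\mu_\Sigma=|\tau_N|\,\sigma_\Sigma$ and
\begin{align*}
\beta_\cS(p)&=\sup\big\{\cL^n(A_p\Sigma\cap\widehat\B_p(z,1)):\ \widehat d_p(0,z)\le1\big\},\\
\beta_\cH(p)&=\sup\big\{\cL^n(E):\ 0\in E\subset A_p\Sigma,\ E\text{ compact},\ \diam_{\widehat d_p}E\le2\big\},
\end{align*}
where $\cL^n$ is the Lebesgue measure of the Euclidean space $(A_p\Sigma,g_p)$.
\end{definition}

Both factors are positive and finite. The measure $\mu_\Sigma$ vanishes on $\Sigma\sm\Sigma_N$.

\begin{lemma}[Graph frame]\label{lem:frame}
Let $p\in\Sigma_D$. There are an adapted frame near $p$ and a partition $\{1,\dots,\q\}=I\cup J$ such that $A_p\Sigma=\spn\{X_i(p):i\in I\}$. On a neighborhood $U$ of $p$ in $\Sigma$ there is a unique frame of $T\Sigma$ of the form
\[
v_i=X_i+\sum_{j\in J}a_{ij}X_j,\qquad i\in I.
\]
The functions $a_{ij}$ are continuous. They are of class $\cC^{k-1}$ if $\Sigma$ is of class $\cC^k$ with $k>1$. Moreover:
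\begin{enumerate}
\item $a_{ij}\equiv0$ on $U$ if $w_j-w_i>N-D$;
\item $a_{ij}=0$ on $U\cap\Sigma_D$ if $w_j>w_i$;
\item $a_{ij}(p)=0$ if $w_j=w_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A constant orthogonal change in each layer gives the adapted frame, and $\sum_{i\in I}w_i=D$. The space $T_p\Sigma$ has a basis $X_i(p)+\xi_i$, $i\in I$, with $\xi_i\in\cD_p^{w_i-1}$. The matrix of its components with indices in $I$ is unipotent. So $T_x\Sigma$ projects isomorphically onto $\spn\{X_i(x):i\in I\}$ for $x$ near $p$. This gives the frame and its regularity.

In $\bigwedge_{i\in I}v_i$, the coefficient of the basis $n$-vector with indices $(I\sm\{i\})\cup\{j\}$ is $\pm a_{ij}$. Thus $a_{ij}(x)\neq0$ implies $d_\Sigma(x)\ge D+w_j-w_i$, which proves (1) and (2). By (2) we have $v_i(p)\in\cD_p^{w_i}$. Hence $\pi_{w_i}v_i(p)\in A_p\Sigma$, which is (3).
\end{proof}

\subsection{Differentiation of measures}

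As in \cite{DM}, the measures $\cS^t$ and $\cH^t$ are obtained by Carath\'eodory's construction with the gauge $\zeta(S)=(\diam S/2)^t$. The covering family $\cF$ consists of the closed balls for $\cS^t$ and of the closed sets for $\cH^t$, in both cases with positive diameter. For a Borel measure $\nu$ we put
\[
\vartheta_\ep(x)=\sup\{\nu(S)/\zeta(S):x\in S\in\cF,\ \diam S<\ep\},\qquad\vartheta=\inf_{\ep>0}\vartheta_\ep.
\]
The function $\vartheta$ is the \emph{Federer density}, denoted by $\mathfrak s^t(\nu,\cdot)$ in the first case and by $\mathfrak h^t(\nu,\cdot)$ in the second. The next lemma is known, see \cite[2.10.17--19]{Fed} and \cite{Mag15,LecM}. We recall its proof.

\begin{lemma}\label{lem:diff}
Let $t>0$, let $\nu$ be a Borel measure on $M$ that is Radon on an open set $O$, and let $E\subset O$.
\begin{itemize}
\item[(i)] If $\limsup_{r\to0}r^{-t}\nu(\B(x,r))>0$ for all $x\in E$, then $E$ is $\sigma$-finite for $\cS^t$, and its $\nu$-null subsets are $\cS^t$-null. If the upper limit is infinite on $E$, then $\cS^t(E)=0$.
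\item[(ii)] Let $\psi$ be $\cS^t$ or $\cH^t$, with corresponding density $\vartheta$. Then $\vartheta$ is Borel. If $E$ is Borel and $0<\vartheta<\infty$ on $E$, then $\nu(E)=\int_E\vartheta\,d\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
If the upper limit exceeds $\lambda$ on a subset $E'$ of an open set $O'\subset O$, the $5r$-covering lemma gives $\lambda\,\cS^t(E')\le5^t\nu(O')$. This implies (i).

Since $d$ is a length distance, each $S\in\cF$ lies in the interior of members of $\cF$ with diameter arbitrarily close to $\diam S$. So $\vartheta_\ep$ is lower semicontinuous and $\vartheta$ is Borel. Let $B\subset E$ be Borel. Summing over coverings gives $\nu(B\cap\{\vartheta_\ep<\lambda\})\le\lambda\psi(B)$. Hence $\nu(B)\le\lambda\psi(B)$ if $\vartheta<\lambda$ on $B$.

Suppose instead that $\vartheta>\lambda$ on $B\subset O'\subset O$, with $O'$ open and $\nu(O')<\infty$. The sets $S\in\cF$ with $S\subset O'$, $\diam S<\ep$ and $\nu(S)>\lambda\zeta(S)$ cover $B$ finely. Vitali's argument selects disjoint such sets $S_j$ with the property that, for each $L$, the set $B$ is covered by $S_1,\dots,S_L$ and by balls of radii $3\diam S_j$, $j>L$. Since $\sum_j\zeta(S_j)\le\nu(O')/\lambda$, letting $L\to\infty$ and $\ep\to0$ gives $\lambda\psi(B)\le\nu(O')$. Thus $\lambda\psi(B)\le\nu(B)$. Now (ii) follows by splitting $E$ into the sets $\{c^j\le\vartheta<c^{j+1}\}$, $j\in\mathbb Z$, and letting $c\downarrow1$.
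\end{proof}

An embedded submanifold is closed in some open set, so the lemma applies to $\sigma_P$ and $\mu_\Sigma$.

\section{Federer densities at points of maximum degree}

The blow-up rests on the observation that the rescaled tangent planes approach a left invariant distribution. This can be integrated along rays by Gronwall's inequality, without differentiating the frame $(v_i)$.

\begin{proof}[Proof of Theorem~\ref{th:blowup}]
Apply Lemma~\ref{lem:frame} with $D=N$, and write $\R^\q=\R^I\times\R^J$, so that $A_p\Sigma=\R^I$. Near the origin, $F_p^{-1}(\Sigma)$ is the graph of a $C^1$ map $\ph$ from a neighborhood of $0\in\R^I$ to $\R^J$, with $\ph(0)=0$. We set
\[
\ph_r=\delta_{1/r}\circ\ph\circ\delta_r,\qquad\Psi_r(y)=F_{p,r}(y,\ph_r(y)).
\]
If $K\subset\R^\q$ is bounded and $r$ is small, every point of $\Sigma\cap F_{p,r}(K)$ is of the form $\Psi_r(y)$ with $(y,\ph_r(y))\in K$.

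\smallskip
{\bf Step 1.} {\it The maps $\ph_r$ converge to $0$ in $C^1_{\rm loc}(\R^I)$, and $A_p\Sigma$ is a subgroup.}

The tangent planes to the graph of $\ph_r$ are spanned by
\[
r^{w_i}(F_{p,r}^{-1})_*v_i=X_i^r+\sum_{j\in J}r^{w_i-w_j}(a_{ij}\circ F_{p,r})\,X_j^r,\qquad i\in I.
\]
Each coefficient in the sum tends to zero, uniformly on bounded parts of the graph. For $w_j>w_i$ it vanishes by Lemma~\ref{lem:frame}(1). For $w_j=w_i$ we use (3) and continuity. For $w_j<w_i$ it suffices that $a_{ij}$ is bounded.

By \eqref{eq:hatX}, $\spn\{\widehat X_i(x):i\in I\}$ is the graph of a linear map $L(x)\colon\R^I\to\R^J$ depending smoothly on $x$, and
\begin{equation}\label{eq:ray}
L(ty,0)\,y=0\qquad\text{for all }y\in\R^I,\ t\in\R.
\end{equation}
Fix $R>0$. By Theorem~\ref{th:known}(ii),
\[
\ep_r=\sup\big\{|D\ph_r(y)-L(y,\ph_r(y))|:\ |y|\le R,\ |\ph_r(y)|\le1\big\}\longrightarrow0.
\]
For $|y|\le R$ and $t\in[0,1]$, let $u(t)=\ph_r(ty)$, so that $u(0)=0$. As long as $|u|\le1$, \eqref{eq:ray} gives $|u'|\le C|u|+R\ep_r$, with $C$ independent of $r$ and $y$. By Gronwall's inequality, for small $r$ the function $|u|$ never reaches $1$, and $|u|\le R\ep_r\exp(C)$.

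Hence $\ph_r\to0$ and $D\ph_r\to L(\cdot,0)$ locally uniformly. This forces $L(\cdot,0)=0$. So the fields $\widehat X_i$, $i\in I$, are tangent to $\R^I$, and so are their brackets. Therefore $A_p\Sigma$ is a subalgebra, that is, a subgroup of $\G_p$.

\smallskip
{\bf Step 2.} {\it Convergence of the measure and of the distance.}

The density of $\mu_\Sigma$ in the parametrization $\Psi_1$ is the continuous function $|(\bigwedge_{i\in I}\partial_i\Psi_1)_N|$. Its value at $0$ is $1$, because $\partial_i\Psi_1(0)=v_i(p)\in X_i(p)+\cD_p^{w_i-1}$. Since $\Psi_r=\Psi_1\circ\delta_r$, we get
\begin{equation}\label{eq:meas}
\mu_\Sigma(\Psi_r(E))=(1+o(1))\,r^N\cL^n(E),
\end{equation}
uniformly for Borel subsets $E$ of a fixed bounded set. Step~1 and Theorem~\ref{th:known}(iii) give
\begin{equation}\label{eq:dist}
\frac{d(\Psi_r(y),\Psi_r(y'))}r\to\widehat d_p(y,y'),\qquad\frac{d(\Psi_r(y),F_{p,r}(z))}r\to\widehat d_p(y,z),
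\end{equation}
locally uniformly in $y,y'\in\R^I$ and $z\in\R^\q$.

\smallskip
{\bf Step 3.} {\it The density $\mathfrak h^N$.}

Let $S\ni p$ be closed, with small diameter $2r$. The set $E=\Psi_r^{-1}(S)$ is compact, contains $0$, and is bounded independently of $S$. By \eqref{eq:dist} its $\widehat d_p$-diameter is at most $2+o(1)$. Dilating $E$ and using \eqref{eq:meas}, we get $\mu_\Sigma(S)\le(1+o(1))r^N\beta_\cH(p)$.

Conversely, let $E$ be a competitor for $\beta_\cH(p)$ with positive measure. Then $\Psi_r(E)$ contains $p$, has diameter at most $(2+o(1))r$, and satisfies \eqref{eq:meas}. Thus $\mathfrak h^N(\mu_\Sigma,p)=\beta_\cH(p)$.

\smallskip
{\bf Step 4.} {\it The density $\mathfrak s^N$.}

Let $S=\B(x,r)\ni p$. Since $M$ is connected, $r\to0$ when $\diam S\to0$. We have $x=F_{p,r}(z)$ with $\widehat d_p(0,z)\le1+o(1)$. For $0<t<1$, the points $z\cdot(\pm te_1)$ are at $\widehat d_p$-distance $t$ from $z$ and $2t$ from each other. So Theorem~\ref{th:known}(iii) gives $\diam S=(2+o(1))r$. By \eqref{eq:dist},
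\[
\Psi_r^{-1}(S)\subset A_p\Sigma\cap\widehat\B_p(z,1+o(1)).
\]
Dilating, we obtain $\mu_\Sigma(S)\le(1+o(1))r^N\beta_\cS(p)$.

Conversely, fix $z$ with $\widehat d_p(0,z)\le1$ and $\ep>0$. For small $r$, the ball $\B(F_{p,r}(z),(1+\ep)r)$ contains both $p$ and $\Psi_r(A_p\Sigma\cap\widehat\B_p(z,1))$. Its diameter is at most $2(1+\ep)r$. By \eqref{eq:meas} and the arbitrariness of $z$ and $\ep$, we conclude that $\mathfrak s^N(\mu_\Sigma,p)=\beta_\cS(p)$.

The last assertion of the theorem follows from Lemma~\ref{lem:diff}(ii).
\end{proof}

\section{Controlled curves and a weighted Morse decomposition}

This section does not involve the SR structure. Its two results will produce large subsets of $\Sigma$ inside small metric balls.

\begin{definition}[Controlled curves]
Let $(u_i)$ be a continuous frame on a $C^1$ manifold $P$, and let $(\ell_i)$ be positive numbers. A Lipschitz curve $\gamma\colon[0,1]\to P$ is \emph{$(\ell_i)$-controlled} for $(u_i)$ if $\dot\gamma=\sum_i h_iu_i(\gamma)$ with $|h_i|\le\ell_i$ a.e.
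\end{definition}

\begin{lemma}[Volume of reachable sets]\label{lem:reach}
Let $(u_1,\dots,u_m)$ be a continuous frame on $P$, and let $\sigma$ be a measure with positive continuous density in charts. Every $p\in P$ has a neighborhood $U$ and a constant $c>0$ with the following property. If $x\in U$ and $\max_i\ell_i\le c$, then the endpoints of the $(\ell_i)$-controlled curves issuing from $x$ contain a compact set $R$ with
\[
\sigma(R)\ge c\,\ell_1\cdots\ell_m.
\]
\end{lemma}

\begin{proof}
Take a chart in which $u_i(p)=e_i$. On a small ball around $p$, every principal submatrix of $(u_1|\cdots|u_m)$ has an inverse with entries bounded by $2$. Relabel the indices so that $\ell_1\ge\dots\ge\ell_m$. For each $j$ there is a continuous field
\[
W_j=\sum_{i\le j}c_{ij}u_i,\qquad|c_{ij}|\le2,
\]
whose first $j$ components are $(0,\dots,0,1)$.

Set $t_j=\ell_j/(2m)$ and $R_0=\{x\}$. Let $R_j$ be the set of points reached from $R_{j-1}$ along integral curves of $W_j$ in a time belonging to $[0,t_j]$. If $U$ and $c$ are small, such curves exist by Peano's theorem and stay in the ball. The sets $R_j$ are compact by the Ascoli--Arzel\`a theorem.

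Let $\Pi_j$ be the projection onto the first $j$ coordinates. Above each point of $\Pi_{j-1}(R_{j-1})$, the set $\Pi_j(R_j)$ contains a segment of length $t_j$. Fubini's theorem gives $\cL^m(R_m)\ge t_1\cdots t_m$.

A point of $R_m$ is reached by $m$ consecutive arcs. Run each of them in time $1/m$. On the $j$-th arc the coefficient of $u_i$ vanishes for $i>j$, and for $i\le j$ it is bounded by $2mt_j=\ell_j\le\ell_i$. So the curve is $(\ell_i)$-controlled.
\end{proof}

\begin{theorem}[Weighted Morse decomposition]\label{th:morse}
Let $\kappa,\theta>0$ and $\theta_1,\dots,\theta_m\ge\theta$. Let $(v_1,\dots,v_m)$ be a continuous frame on an open set $U\subset\R^m$, of class $\cC^{\kappa-1}$ if $\kappa>1$. Then every set $Z\subset U$ is a countable union of sets $Z'$ with the following property.

There are a $C^1$ submanifold $P\subset U$ containing $Z'$, a set $I'\subset\{1,\dots,m\}$ and a continuous frame $(u_i)_{i\in I'}$ of $P$ such that, for every $x\in Z'$, the $(r^{\theta_i})_{i\in I'}$-controlled curves $\gamma$ in $P$ issuing from $x$ satisfy, as $r\to0$:
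\begin{itemize}
\item[(a)] $\dot\gamma=\sum_{i=1}^mh_iv_i(\gamma)$ with $h_i=O(r^{\theta_i})$;
\item[(b)] $f\circ\gamma=O(r^{\lambda\theta})$, whenever $\lambda\in\{\kappa,\kappa-1,\dots\}$ is positive and $f$ is a $\cC^\lambda$ function, defined near $x$, that vanishes on $Z$.
\end{itemize}
These bounds are uniform on $[0,1]$ and with respect to $\gamma$. They may depend on $x$ and $f$.
\end{theorem}

\begin{proof}
We argue by induction on $m+\lceil\kappa\rceil$. The case $m=0$ is trivial. If $\kappa\le1$, we take $Z'=Z$, $P=U$ and $u_i=v_i$. Then $|\gamma-x|=O(r^\theta)$, and (b) follows from H\"older continuity.

Let $\kappa>1$ and $m\ge1$. Order the indices so that $\theta_1\le\dots\le\theta_m$. For $x\in Z$, let $\mathcal I_x$ be the set of germs at $x$ of $\cC^\kappa$ functions vanishing on $Z$. Let $\iota(x)$ be the least index $i$ such that
\[
\theta_i<\kappa\theta\qquad\text{and}\qquad v_if(x)\neq0\ \text{ for some }f\in\mathcal I_x,
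\]
with $\iota(x)=\infty$ if there is none. We decompose each set $Z_i=\{x\in Z:\iota(x)=i\}$ separately.

\smallskip
{\bf Step 1.} {\it The set $Z_\infty$.}

Apply the inductive hypothesis to $Z_\infty$, with $\kappa-1$ in place of $\kappa$. This gives (a), and (b) for $\lambda\le\kappa-1$. Let $x$ belong to one of the pieces and let $f\in\mathcal I_x$.

If $\theta_i<\kappa\theta$, the $\cC^{\kappa-1}$ function $v_if$ vanishes on $Z_\infty$ near $x$. Hence
\[
h_i\,(v_if)\circ\gamma=O(r^{\theta_i+(\kappa-1)\theta})=O(r^{\kappa\theta}).
\]
If $\theta_i\ge\kappa\theta$, the same bound follows from (a) alone. Thus $(f\circ\gamma)'=O(r^{\kappa\theta})$. Since $f(x)=0$, we obtain (b) for $\lambda=\kappa$.

\smallskip
{\bf Step 2.} {\it The sets $Z_i$ with $i$ finite.}

Each point of $Z_i$ has a neighborhood $W$ with a function $\phi\in\cC^\kappa(W)$ that vanishes on $Z\cap W$ and satisfies $v_i\phi\neq0$ on $W$. After shrinking $W$, the set $H=\{\phi=0\}$ is a $\cC^\kappa$ graph over an open subset of $\R^{m-1}$. Countably many such sets $W$ cover $Z_i$, so it suffices to decompose $Z_i\cap W$.

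The fields
\[
v_j'=v_j-b_jv_i,\qquad b_j=\frac{v_j\phi}{v_i\phi},\qquad j\ne i,
\]
form a $\cC^{\kappa-1}$ frame of $H$. By the minimality in the definition of $\iota$, the $\cC^{\kappa-1}$ functions $b_j$ with $j<i$ vanish on $Z_i\cap W$.

In the graph coordinates of $H$, apply the inductive hypothesis to $Z_i\cap W$. We use the same $\kappa$ and $\theta$, the frame $(v_j')_{j\ne i}$, and the weights $(\theta_j)_{j\neq i}$. For $\lambda\le\kappa$, a $\cC^\lambda$ function restricts to a $\cC^\lambda$ function on $H$, so (b) holds. Moreover,
\[
\dot\gamma=\sum_{j\ne i}h_jv_j'=\sum_{j\ne i}h_jv_j-\Big(\sum_{j\ne i}h_jb_j\Big)v_i,\qquad h_j=O(r^{\theta_j}).
\]
For $j>i$ we have $h_jb_j=O(r^{\theta_j})=O(r^{\theta_i})$. For $j<i$, the inductive bound (b) with $\lambda=\kappa-1$ gives
\[
h_jb_j=O(r^{\theta_j+(\kappa-1)\theta})=O(r^{\kappa\theta})=O(r^{\theta_i}),
\]
because $\theta_i<\kappa\theta$. This proves (a).
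\end{proof}

\section{Size of the sets of lower degree}

\subsection{H\"older regular submanifolds}

We combine the previous section with Lemma~\ref{lem:frame}. The optimal exponent comes from property (1) of that lemma: near $\Sigma_D$, the field $v_i$ has no component of weight larger than $w_i+N-D$.

\begin{proof}[Proof of Theorem~\ref{th:size}]
It suffices to consider $Z=\Sigma_D\cap U$, where $U$ is a small neighborhood given by Lemma~\ref{lem:frame} at a point of $\Sigma_D$. We identify $U$ with an open subset of $\R^n$ through a parametrization of class $C^1\cap\cC^k$. Set
\[
\theta=\max\Big\{1,\frac{1+b}k\Big\},\qquad\theta_i=w_i+\theta-1\quad(i\in I),\qquad\Theta=\sum_{i\in I}\theta_i=D+n(\theta-1).
\]
In case (i) we have $\Theta=D$. In case (ii), $\Theta$ is the exponent in the statement. Let $a$ be the vector of all $a_{ij}$ with $w_j>w_i$. It vanishes on $Z$, and $a_{ij}\equiv0$ if $w_j>w_i+b$.

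\smallskip
{\bf Step 1.} {\it Let $r\le1$, and let $\gamma$ be a curve in $U$ with $\dot\gamma=\sum_{i\in I}h_iv_i$. Assume that $|h_i|\le\Lambda r^{\theta_i}$ and $|a\circ\gamma|\le\eta\,r^{(k-1)\theta}$. Then $\dot\gamma=\sum_{l=1}^\q g_lX_l$, where}
\begin{equation}\label{eq:key}
|g_l|\le C\Lambda\,(r^{\theta-1}+\eta)\,r^{w_l}.
\end{equation}

For $i\in I$ we have $g_i=h_i$, so the bound is clear. For $j\in J$ we have $g_j=\sum_ih_ia_{ij}$. The terms with $w_i\ge w_j$ are bounded by $C\Lambda r^{\theta-1}r^{w_j}$. The other nonzero terms have $w_i<w_j\le w_i+b$. Since $k\theta\ge1+b$, they are bounded by
\[
\Lambda\eta\,r^{w_i-1+k\theta}\le\Lambda\eta\,r^{w_i+b}\le\Lambda\eta\,r^{w_j}.
\]

\smallskip
{\bf Step 2.} {\it If $k>1$, then $Z$ is $\sigma$-finite for $\cS^\Theta$, and its $\sigma_\Sigma$-null subsets are $\cS^\Theta$-null.}

Apply Theorem~\ref{th:morse} to $Z$ and $(v_i)_{i\in I}$, with $\kappa=k-1$. Consider one piece $Z'\subset P$, with index set $I'\subset I$. If $I'$ is empty, $Z'$ is countable. Otherwise set $\Theta'=\sum_{i\in I'}\theta_i$ and fix $x\in Z'$.

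By (a), and by (b) applied to the components of $a$, the $(r^{\theta_i})$-controlled curves in $P$ issuing from $x$ satisfy the assumptions of Step~1. Here $\Lambda$ and $\eta$ do not depend on $r$. By Theorem~\ref{th:known}(i), these curves end in $\B(x,C_xr)$. Lemma~\ref{lem:reach} then gives
\[
\sigma_P(\B(x,C_xr))\ge c_xr^{\Theta'}\qquad\text{for all small }r.
\]
We now use Lemma~\ref{lem:diff}(i). If $I'\neq I$, then $\Theta'<\Theta$, hence $\cS^\Theta(Z')=0$. If $I'=I$, then $P$ is open in $\Sigma$ and $\Theta'=\Theta$, so the claim holds for $Z'$.

This completes Step~2. It also proves (i), since there $k\ge1+b\ge2$.

\smallskip
{\bf Step 3.} {\it There is a set $Z^*\subset Z$ with $\cS^\Theta(Z\sm Z^*)=0$ such that}
\begin{equation}\label{eq:littleo}
a(y)=o(|y-x|^{k-1})\quad\text{as }y\to x,\qquad\text{for every }x\in Z^*.
\end{equation}

If $k=1$, we take $Z^*=Z$ and use the continuity of $a$. If $k>1$, let $Z^*$ be the set of points of $Z$ at which $Z$ has Lebesgue density one. Then $\cS^\Theta(Z\sm Z^*)=0$ by Step~2, and $\dist(y,Z^*)=o(|y-x|)$ for each $x\in Z^*$.

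We claim that every $\cC^\lambda$ function $f$ vanishing on $Z^*$ satisfies $f(y)=o(|y-x|^\lambda)$ at each $x\in Z^*$. For $\lambda\le1$ this follows from $|f(y)|\le C\dist(y,Z^*)^\lambda$. For $\lambda>1$, the case $\lambda=1$ shows that $\nabla f$ vanishes on $Z^*$. By induction on $\lceil\lambda\rceil$ we get $\nabla f(y)=o(|y-x|^{\lambda-1})$, and we integrate along segments. This proves the claim and \eqref{eq:littleo}.

\smallskip
{\bf Step 4.} {\it If $k<1+b$, then $\cS^\Theta(Z^*)=0$.}

Now $\theta>1$. Fix $x\in Z^*$ and $\Lambda>1$, and consider the curves issuing from $x$ that are $(\Lambda r^{\theta_i})$-controlled for $(v_i)$. They satisfy $|\gamma-x|\le C\Lambda r^\theta$. By \eqref{eq:littleo}, Step~1 applies with $\eta=o(1)$ as $r\to0$. So \eqref{eq:key} gives $g_l=o(r^{w_l})$, and for small $r$ these curves end in $\B(x,r)$. Lemma~\ref{lem:reach} yields
\[
\liminf_{r\to0}r^{-\Theta}\sigma_\Sigma(\B(x,r))\ge c\Lambda^n,
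\]
with $c$ independent of $\Lambda$. The density is therefore infinite, and Lemma~\ref{lem:diff}(i) completes the proof of (ii).
\end{proof}

\subsection{Transversal submanifolds}

With $C^1$ regularity only, we apply Lemma~\ref{lem:reach} in the ambient manifold and count balls by volume.

\begin{theorem}[Negligibility for transversal submanifolds]\label{th:transv}
If $\Sigma$ is a transversal $C^1$ submanifold of degree $N$, then $\cS^N(\Sigma\sm\Sigma_N)=0$.
\end{theorem}

\begin{proof}
We may assume that $n<\q$. Set $w=w_{\q-n+1}$, so that
\begin{equation}\label{eq:summax}
\sum_{j=1}^\q\max\{w_j,w\}=N+(\q-n)w.
\end{equation}
Let $\cS^N_\infty$ be the spherical content, defined with no restriction on the size of the covering balls. Let $B_g$ denote Riemannian balls. We claim that
\begin{equation}\label{eq:content}
\cS_\infty^N(\Sigma\cap B_g(p,\rho))=o(\rho^n)\quad\text{as }\rho\to0,\qquad\text{for every }p\in\Sigma\sm\Sigma_N.
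\end{equation}

Fix such a point $p$ and set $T=T_p\Sigma$. If both $T+\cD_p^w=T_pM$ and $T\cap\cD_p^{w-1}=0$, then $A_p\Sigma$ contains every $V_p^j$ with $j>w$ and has no component in the layers $j<w$. This would give $d_\Sigma(p)=N$. So one of the two conditions fails.

We work in a smooth chart centered at $p$, and replace $B_g(p,\rho)$ by the Euclidean ball $B_\rho$. The points of $\Sigma\cap B_\rho$ are at distance $o(\rho)$ from $T$. Fix $K\ge1$ and write $\rho=Kr^w$. Let $x_1,\dots,x_L$ be a maximal $r$-separated subset of $\Sigma\cap B_\rho$ for the distance $d$. Then $\cS_\infty^N(\Sigma\cap B_\rho)\le Lr^N$.

By Theorem~\ref{th:known}(i), there is $c_0\in(0,1)$ such that curves near $p$ that are $(c_0r^{w_j})$-controlled for $(X_j)$ have endpoints at distance less than $r/2$ from each other. We set $\ell_j=c_0r^{\max\{w_j,w\}}$. The constants $C$ below do not depend on $r$ or $K$.

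\smallskip
{\bf Case 1.} {\it A nonzero linear form $\xi$ vanishes on $T+\cD^w_p$.}

Take $K=1$. Lemma~\ref{lem:reach}, applied at the points $x_a$ to $(X_j)$ and $(\ell_j)$, gives pairwise disjoint sets $R_a\subset B_{C\rho}$. By \eqref{eq:summax}, each has volume at least $C^{-1}r^N\rho^{\q-n}$.

On $B_{C\rho}$ we have $\xi(X_j)=o(1)$ if $w_j\le w$, while $\ell_j=o(\rho)$ if $w_j>w$. Also $\xi(x_a)=o(\rho)$. So all the sets $R_a$ lie in a slab $|\xi|=o(\rho)$. Comparing volumes gives $Lr^N\rho^{\q-n}=o(\rho^\q)$, which proves \eqref{eq:content}.

\smallskip
{\bf Case 2.} {\it We have $T\cap\cD_p^{w-1}\neq0$.}

Replace the fields $X_j$ with $w_j<w$ by constant linear combinations $Y_j$ that form a frame of $\cD^{w-1}$ with $Y_1(p)\in T$. Set $Y_j=X_j$ for $w_j\ge w$. Replace $\ell_1$ by $\rho$, and keep the other $\ell_j$. Since $\rho=o(r^{w-1})$, for small $r$ the $(\ell_j)$-controlled curves for $(Y_j)$ are $(c_0r^{w_j})$-controlled for $(X_j)$.

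Lemma~\ref{lem:reach} gives pairwise disjoint sets $R_a\subset B_{C\rho}$, each of volume at least $C^{-1}Kr^{N+(\q-n)w}$. On $B_{C\rho}$ we have $\dist(Y_1,T)=o(1)$. So these sets lie within distance $Cr^w+o(\rho)\le2Cr^w$ of $T$. Comparing volumes gives
\[
LKr^{N+(\q-n)w}\le C\rho^nr^{(\q-n)w},
\]
that is, $Lr^N\le C\rho^n/K$ for small $\rho$. Since $K$ is arbitrary, \eqref{eq:content} follows.

\smallskip
Finally, let $\Omega\subset\Sigma$ be relatively open with $\sigma_\Sigma(\Omega)<\infty$, and let $\ep>0$. By \eqref{eq:content}, each $p\in\Omega\sm\Sigma_N$ has a radius $\rho<1$ such that $\Sigma\cap B_g(p,\rho)\subset\Omega$ and
\[
\cS^N_\infty(\Sigma\cap B_g(p,5\rho))\le\ep\,\sigma_\Sigma(B_g(p,\rho)).
\]
The $5r$-covering lemma gives $\cS^N_\infty(\Omega\sm\Sigma_N)\le\ep\,\sigma_\Sigma(\Omega)$. So this set has zero content, and hence zero $\cS^N$ measure.
\end{proof}

\section{Deriving the area formula}

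\begin{proof}[Proof of Theorem~\ref{th:area}]
We first show that $\Sigma\sm\Sigma_N$ is negligible. In case (b) this is Theorem~\ref{th:transv}. In case (a), suppose that $\Sigma_D\neq\emptyset$ for some $D<N$. Then $s\ge2$ and $D\ge n$, so $b=\min\{s-1,N-D\}\le e$. The function $t\mapsto n(1+t)/(n+t)$ is nondecreasing, hence
\[
n\Big(\frac{1+b}{k_*}-1\Big)\le b\le N-D.
\]
Apply Theorem~\ref{th:size} with $k=k_*$. Either $\Sigma_D$ is $\sigma$-finite for $\cS^D$, with $D<N$, or $\cS^\Theta(\Sigma_D)=0$ for some $\Theta\le N$. In both cases $\cS^N(\Sigma_D)=0$.

The measures $\cH^N$ and $\mu_\Sigma$ also vanish on $\Sigma\sm\Sigma_N$. So \eqref{eq:area} follows from Theorem~\ref{th:blowup}.

Applying Theorem~\ref{th:known}(i) to the curves $t\mapsto F_{p,r}(tx)$, and then (iii), we get $\widehat d_p(0,x)\le C\max_i|x_i|^{1/w_i}$, with $C$ locally uniform in $p$. Thus $\beta_\cS$ is bounded away from zero on compact subsets of $\Sigma$, and these have finite $\cS^N$ measure by \eqref{eq:area}. Since $\mu_\Sigma(\Sigma_N)>0$, we also have $\cS^N(\Sigma)>0$. So the Hausdorff dimension of $\Sigma$ is $N$.
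\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
Let $\nu$ be a local unit normal and let $\nu_\cD=\pi_1\nu$. Then $|\tau_{Q-1}|=|\nu_\cD|$, so the points of degree $Q-1$ are exactly the noncharacteristic ones.

Suppose that the degree $N$ of $\Sigma$ were smaller than $Q-1$. At a point $p\in\Sigma_N$, the space $A_p\Sigma$ would contain $V_p^1$, and it would be a proper subalgebra by Theorem~\ref{th:blowup}. This is impossible, since $V^1_p$ generates. Hence $N=Q-1$, the hypersurface is transversal, and Theorem~\ref{th:area}(b) applies.

By definition, $\sigma_\Sigma^{SR}=\|\omega\|_g|\nu_\cD|\,\sigma_\Sigma=\|\omega\|_g\,\mu_\Sigma$. At a noncharacteristic point we have $A_p\Sigma=\nu_\cD(p)^\perp$, so $\beta_\cS(p)$ is the spherical factor $\beta_{d,g}(\nu_\cD(p))$ of \cite{DM}. The formula follows from \eqref{eq:area}.
\end{proof}

\begin{rmk}
In a stratified group with a graded left invariant metric $g$, we may replace $d$ by any homogeneous distance. With left invariant frames, Theorem~\ref{th:known} holds with $\widehat d_p=d$. Moreover, balls of radius $r$ have diameter $2r$, since horizontal lines are geodesics. This identity replaces the diameter estimates in Lemma~\ref{lem:diff} and in the proof of Theorem~\ref{th:blowup}. The rest is unchanged.
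\end{rmk}

\section{Optimality of the regularity}

We construct a graph whose differential has rank at most one everywhere, and which is spread in a higher layer over a Cantor set of critical points.

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Let $m=2^n$. Let $\mathbb K$ be any stratified group of step $s$, and let $Y\neq0$ belong to its layer of weight $1+e$. The product $\G=\R^n\times\mathbb K^m$ is stratified of step $s$. It contains the abelian homogeneous subgroup $\R^n\times(\exp\R Y)^m\simeq\R^n\times\R^m$. On this subgroup, $d$ is comparable to $|x-x'|+|z-z'|^{1/(1+e)}$, and the coordinate fields are left invariant. So the graph $\Sigma$ of a $C^1$ map $f\colon\R^n\to\R^m$ satisfies
\begin{equation}\label{eq:degrank}
d_\Sigma(x,f(x))=n+e\,\rank Df(x).
\end{equation}

Fix $0<\rho<1/2$ and $k'>k$, and set $t=\rho^{k'}<1/2$. In the interior of $K=[0,1]^n$ choose $m$ pairwise disjoint closed cubes $K_j=T_j(K)$, where $T_j(x)=\rho x+c_j$. Choose smooth functions $\psi_j$, with pairwise disjoint compact supports in the interior of $K$, such that $\psi_j=1$ near $K_j$. Set $\psi=(\psi_1,\dots,\psi_m)$. Then $\rank D\psi\le1$ everywhere, and $D\psi$ is supported in $\operatorname{int}K\sm\bigcup_jK_j$.

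For a word $u=(j_0,\dots,j_{l-1})$ of length $|u|=l$, let $T_u=T_{j_0}\circ\dots\circ T_{j_{l-1}}$. We define
\[
f=\sum_{l=0}^\infty t^lf_l,\qquad f_l=\sum_{|u|=l}\psi\circ T_u^{-1}.
\]
The summands of $f_l$ have disjoint supports, so $\|D^if_l\|_\infty\le C_i\rho^{-il}$ for every $i$. By interpolation, the $\cC^k$ norm of $f_l$ is at most $C\rho^{-kl}$. Since $t<\rho^k\le\rho$, the series converges in $\cC^k$ and in $C^1$.

As $u$ ranges over all words, the differentials $D(\psi\circ T_u^{-1})$ have pairwise disjoint supports. None of these supports meets the Cantor set $E=\bigcap_l\bigcup_{|u|=l}T_u(K)$. Hence $\rank Df\le1$ everywhere, with equality somewhere, and $Df=0$ on $E$. By \eqref{eq:degrank}, $\Sigma$ has degree $N=n+e$, and the graph $\Gamma$ of $f|_E$ is contained in $\Sigma_n$.

At the point $x\in E$ with code $(j_0,j_1,\dots)$ we have $f(x)=\sum_lt^l\mathbf e_{j_l}$, where $(\mathbf e_j)$ is the canonical basis of $\R^m$. If the codes of $x$ and $x'$ first differ at the index $l$, then
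\[
|f(x)-f(x')|\ge t^l-\sum_{i>l}t^i=\frac{1-2t}{1-t}\,t^l.
\]
The corresponding points of $\Gamma$ are therefore at distance at least $c\,t^{l/(1+e)}$, with $c>0$ independent of $l$.

Give $\Gamma$ the probability measure induced by the uniform product measure on the codes. A set of diameter less than $c\,t^{l/(1+e)}$ has measure at most $m^{-l}$. By the mass distribution principle,
\[
\dim_H\Gamma\ge\frac{(1+e)\log m}{\log(1/t)}=\frac{n(1+e)}{k'}\cdot\frac{\log2}{\log(1/\rho)}.
\]
As $k'\downarrow k$ and $\rho\uparrow1/2$, the right-hand side tends to $n(1+e)/k$, which is larger than $n+e$. A suitable choice of $k'$ and $\rho$ completes the proof.
\end{proof}

\begin{rmk}
In these examples $\mu_\Sigma(\Gamma)=0$ and $\cS^N(\Gamma)=\infty$, so \eqref{eq:area} fails. The construction works for every $k\ge1$, and gives $\dim_H\Sigma_n$ arbitrarily close to $n(1+e)/k$ when $k<1+e$. Thus the exponent $\Theta$ of Theorem~\ref{th:size}(ii) cannot be lowered when $D=n$ and $N\le n+s-1$.
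\end{rmk}

\end{document}
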